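\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\operatorname{ind}}

\title{Existence of harmonic sections of sphere bundles and of harmonic $G_2$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study harmonic sections of sphere bundles over closed seven-manifolds, where minimisers of the total bending may be singular, and we show that their singularities disappear for generic data. It follows that a generic Riemannian metric on a closed spin seven-manifold is induced by a smooth $G_2$-structure of least energy, and by infinitely many harmonic $G_2$-structures. The same conclusions hold for the sphere bundle of any Riemannian vector bundle of rank at least eight with a generic metric connection.
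\end{abstract}

\tableofcontents

\section{Introduction}

The energy of maps, whose critical points are the harmonic maps of Eells and Sampson \cite{ES}, also measures geometric structures. For a unit section $\sigma$ of a Riemannian vector bundle with the Sasaki metric, it reduces to the \emph{total bending} $\frac12\int\|\nabla\sigma\|^2$. Critical points among unit sections are called \emph{harmonic sections}. They were studied for vector fields by Wiegmink \cite{Wi}, and for $G$-structures by Wood \cite{Wo}. Gonz\'alez-D\'avila, Mart\'in Cabrera and Salvai \cite{GMS} treated general sphere bundles and found many examples, among them the forms of nearly K\"ahler, nearly parallel $G_2$ and Sasakian manifolds. All these examples require special metrics. This leaves the basic question of whether a given metric carries a harmonic structure at all.

The question has received most attention for $G_2$-structures. Those inducing a given metric correspond to unit spinors, and the harmonic ones are those whose torsion is divergence-free. Their existence was raised by Grigorian \cite{G1}, and it motivates the flows studied in \cite{Ba,DGK,G2,LS}. As far as we know, smooth solutions have been obtained only under hypotheses of small torsion or entropy, of symmetry, or of special torsion type.

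The difficulty is regularity. Improving on Schoen and Uhlenbeck \cite{SU} and on Lin and Wang \cite{LW2}, Li \cite{Li} recently proved that stable stationary harmonic maps into $S^k$, $k\ge7$, are smooth in dimensions up to six. This is sharp, because the equator map $x\mapsto(x/|x|,0)$ from the ball of $\R^7$ into $S^7$ is a minimiser \cite{JK}. Unit spinors on a seven-manifold lie exactly in this first singular case.

In this paper we answer the existence question for generic metrics. We prove in Theorem \ref{thG2} that \emph{on every closed spin seven-manifold, a generic metric is induced by a smooth $G_2$-structure of least energy, and by infinitely many harmonic $G_2$-structures}. Theorem \ref{thconn} gives the same conclusions for any sphere bundle with fibre $S^k$, $k\ge7$, and a generic connection. Example \ref{exsing} shows that for special connections every minimiser is singular. We do not know whether the existence statements for $G_2$-structures hold for all metrics.

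The proof rests on a count. A singular point can move in seven directions, whereas its tangent map has Morse index at least eight. Singularities should therefore occur only in positive codimension. This scheme comes from the generic regularity theory of minimal submanifolds, which began with Hardt and Simon \cite{HS} and Smale \cite{Sm}; we borrow its Fredholm form from Li and Wang \cite{LiW} and from Carlotto, Li and Wang \cite{CLW}. Deformations of singular harmonic maps are studied in \cite{HM,GL}. For spinors the connection cannot be varied independently of the metric, and the main new point is that variations of the metric still suffice (Lemma \ref{lemjets}). The critical points of large energy come from a Ginzburg--Landau min-max, modelled on the work of Karpukhin and Stern \cite{KS} and of Gaspar and Guaraco \cite{GG}.

\section{Preliminaries}

Throughout, $(M,g)$ is a closed connected Riemannian seven-manifold and $\E\to M$ is a real vector bundle of rank $k+1\ge8$, with a fibre metric and a metric connection $\nabla$. The total bending of a unit section $\sigma$ of Sobolev class $H^1$ is $B(\sigma)=\frac12\int_M\|\nabla\sigma\|^2dv$. The section is \emph{harmonic} if it solves
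\begin{equation}\label{harm}
\nabla^*\nabla\sigma=\|\nabla\sigma\|^2\sigma ,
\end{equation}
and \emph{weakly harmonic} if it does so weakly. The Hessian form on sections $\zeta\perp\sigma$, and the associated Jacobi operator, are (see \cite{GMS})
\[
Q(\zeta)=\int_M\big(\|\nabla\zeta\|^2-\|\nabla\sigma\|^2\|\zeta\|^2\big)dv,\qquad
L\zeta=(\nabla^*\nabla\zeta)^\perp-\|\nabla\sigma\|^2\zeta .
\]
Here $\zeta^\perp=\zeta-\langle\zeta,\sigma\rangle\sigma$. The \emph{index} of $\sigma$ is the index of the form $\zeta\mapsto Q(\zeta^\perp)$ on smooth sections of $\E$. We call $\sigma$ \emph{stable} on an open set if this form is non-negative on sections compactly supported there.

We shall also use the Ginzburg--Landau energy
\[
B_\varepsilon(u)=\int_M\Big(\tfrac12\|\nabla u\|^2+\varepsilon^{-2}W(\|u\|)\Big)dv .
\]
Here $W(t)=\frac14(1-t^2)^2$ for $t\le2$, and $W$ is continued as a smooth increasing function with bounded second derivative. By the maximum principle, critical points satisfy $\|u\|\le1$ and
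\begin{equation}\label{GL}
\nabla^*\nabla u=\lambda u,\qquad \lambda=\varepsilon^{-2}(1-\|u\|^2).
\end{equation}

The theory of maps applies to sections in the following way. A section $u$ is an equivariant map $\hat u$ from the orthonormal frame bundle of $\E$ to $\R^{k+1}$. For the connection metric on the frame bundle and a constant $c>0$, we have $\|d\hat u\|^2=\|\nabla u\|^2+c\|u\|^2$, and $-\Delta\hat u$ corresponds to $\nabla^*\nabla u+cu$. So \eqref{harm} is the harmonic map equation for $\hat\sigma$, and \eqref{GL} is the usual Ginzburg--Landau equation for $\hat u/\sqrt{1+c\varepsilon^2}$.

We call $\sigma$ \emph{stationary} if $\hat\sigma$ is a stationary harmonic map. Minimisers of $B$ are stationary: the stress tensor of $\hat\sigma$ is invariant, so it suffices to test it with invariant vector fields, and their flows preserve equivariance.

Applying the results of \cite{Be,Lin,CS,LW1} on the frame bundle gives the first two facts below. The third is the theorem of Li.

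\begin{enumerate}[(F1)]
\item Stationary sections satisfy the monotonicity formula. They are smooth, with estimates, wherever $r^{-5}\int_{B_r}\|\nabla\sigma\|^2$ and $r$ are small enough.
\item Consider a sequence, with bounded energy, of stationary sections or of solutions of \eqref{GL} with $\varepsilon\to0$. A subsequence converges weakly to a weakly harmonic unit section. Outside a closed set $\Sigma$ of finite $\mathcal H^5$-measure, the convergence is locally $C^1$ and no energy is lost. The measure $\nu$ of the lost energy has no atoms. If $\nu=0$, the limit is stationary. The same holds locally for rescalings about a point, whose limits are maps $\R^7\to S^k$.
\item \cite{Li} For $k\ge7$, the singular set of a stable stationary harmonic map into $S^k$ has Hausdorff codimension at least seven.
\end{enumerate}
Note that the set $\Sigma$ in (F2) has zero $H^1$-capacity.

\section{Singularities of harmonic sections of sphere bundles}

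The first lemma prevents concentration of energy, as in \cite{HW,KS}.

\begin{lemma}\label{lemstab}
Let $u$ be a solution of \eqref{GL}, or a weakly harmonic unit section, in which case we put $\lambda=\|\nabla u\|^2$. Suppose that $u$ is stable on an open set where $\E$ has an orthonormal frame $\{a\}$ with $\|\nabla a\|\le\kappa$. Then every smooth function $f$ compactly supported in that set satisfies
\begin{equation}\label{stab}
\int(\lambda+\|\nabla u\|^2)f^2\le C\int(\|df\|^2+\kappa^2f^2),
\end{equation}
where $C$ depends only on $k$.
\end{lemma}

\begin{proof}
Put $q(v,w)=\int\langle\nabla v,\nabla w\rangle-\lambda\langle v,w\rangle$ and $u_a=\langle u,a\rangle$. Suppose first that $\kappa=0$. The equation of $u$ gives, for bounded $h\in H^1_0$,
\[
q(hu,hu)=\int\|u\|^2\|dh\|^2,\qquad q(fa,hu)=\int\langle dh,u_a\,df-f\,du_a\rangle .
\]
The first identity shows that $\int\|\nabla(fu)\|^2\le\int(\lambda f^2+\|df\|^2)$. Hence $\int f^2\|\nabla u\|^2\le\int(2\lambda f^2+4\|df\|^2)$. For $w_a=fa-fu_au$ we obtain
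\begin{align*}
\sum_aq(w_a,w_a)&\le\int\Big((k+1)(\|df\|^2-\lambda f^2)+2f^2\|\nabla u\|^2+\|\nabla(fu)\|^2\Big)\\
&\le\int\big(C\|df\|^2-3\lambda f^2\big).
\end{align*}
The Hessian of $B_\varepsilon$ contains the further term $2\varepsilon^{-2}\langle u,w_a\rangle^2$. Its sum over $a$ is $2\lambda f^2\|u\|^2(1-\|u\|^2)\le\frac12\lambda f^2$. Stability now gives \eqref{stab}. When $\kappa>0$, the additional terms are $O(\kappa|f|\,\|\nabla(fu)\|+\kappa^2f^2)$, and they are absorbed by Young's inequality.
\end{proof}

\begin{definition}
A point $x$ is a \emph{conical singularity} of $\sigma$ if $\sigma$ is smooth and harmonic on a punctured neighbourhood of $x$ and, in a smooth orthonormal frame, the maps $y\mapsto\sigma(\exp_x ry)$ converge in $C^\infty_{\rm loc}(\R^7\setminus0)$ as $r\to0$ to $y\mapsto v(y/|y|)$. Here $v:S^6\to S^k$ is a non-constant harmonic map, called the \emph{link}.
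\end{definition}

\begin{proposition}\label{propcone}
A stationary section of finite index is smooth outside a finite set of conical singularities.
\end{proposition}

\begin{proof}
Fix $x\in M$. The section $\sigma$ is stable on a punctured ball about $x$, since otherwise there would be infinitely many negative directions with disjoint supports. Take a sequence of rescalings about $x$ and apply (F2). By \eqref{stab} and the zero capacity of $\Sigma$, the measure $\nu$ vanishes away from the origin, and hence everywhere. So the limit is stationary, stable on $\R^7\setminus0$, and homogeneous by monotonicity. Its singular set is invariant under dilations, so it is contained in $\{0\}$ by (F3). By (F1) the convergence is smooth on $\R^7\setminus0$.

Thus $\sigma$ is smooth on a punctured ball about each point, with scale-invariant bounds on all derivatives. In particular the singular set is finite. At a singular point, every limit is non-constant by (F1).

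Uniqueness of the limit is Simon's theorem \cite{Si}. We recall the argument, to check that the connection does no harm. The map $u(t,\theta)=\sigma(\exp_xe^{-t}\theta)$ has bounded derivatives of all orders, $u_t\to0$, and
\[
u_{tt}+|u_t|^2u-5u_t+\tau(u)=O(e^{-t}).
\]
Here $\tau$ is the tension field on $S^6$, and the bound on the error also holds for its derivatives. Let $\mathcal E(t)$ be the energy of $u(t,\cdot)$. With $L^2(S^6)$-norms,
\[
\big(\mathcal E-\tfrac12\|u_t\|^2\big)'=-5\|u_t\|^2+O(e^{-t}).
\]
Hence $\mathcal E$ has a limit $\mathcal E_\infty$, and $G(t)=e^{-t}+\int_t^\infty\|u_s\|^2ds$ satisfies $G\le C(|\mathcal E-\mathcal E_\infty|+e^{-t})$.

The \L ojasiewicz--Simon inequality \cite{Si}, applied near the compact set of limits, gives $|\mathcal E-\mathcal E_\infty|^\alpha\le C\|\tau(u)\|^2$ for some $\alpha\in(1,2)$. Elliptic estimates for $u_t$ give $\|\tau(u)\|^2\le C(G(t-1)-G(t+1))$. Therefore
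\[
G(t+1)^\alpha\le C\big(G(t-1)-G(t+1)\big),
\]
and so $G(t)=O(t^{-1/(\alpha-1)})$. As $1/(\alpha-1)>1$, the Cauchy--Schwarz inequality on dyadic intervals gives $\int^\infty\|u_t\|\,dt<\infty$. Thus $u(t,\cdot)$ converges.
\end{proof}

The next lemma combines an observation of El Soufi \cite{El} with a computation of Lin and Wang \cite{LW2}.

\begin{lemma}\label{lemindex}
A non-constant harmonic map $v:S^6\to S^k$, $k\ge7$, has Morse index at least $8$.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobi operator of $v$. That of the cone $\bar v(y)=v(y/|y|)$ is
\begin{equation}\label{model}
-\partial_r^2-6r^{-1}\partial_r+r^{-2}J .
\end{equation}
It annihilates $r^\gamma w$ exactly when $Jw=\gamma(\gamma+5)w$. The seven fields $\partial_j\bar v$ lie in its kernel and have $\gamma=-1$. They are linearly independent, because a cone which is smooth off the origin and invariant along a line is constant. So $-4$ is an eigenvalue of $J$ of multiplicity at least $7$. It remains to find a smaller one.

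Suppose that $J\ge-4$, and put $f=\|dv\|$. Testing with $f(a-\langle a,v\rangle v)$ and summing over an orthonormal basis $\{a\}$ of $\R^{k+1}$ gives
\[
\tfrac57\int f^4\le\tfrac{k-2}{k}\int f^4\le\int\|df\|^2+4\int f^2 .
\]
The Bochner formula gives $\int\|\nabla dv\|^2\le\frac56\int f^4-5\int f^2$. Since $\nabla dv$ is symmetric and trace-free, $\|df\|^2\le\frac56\|\nabla dv\|^2$. Hence
\[
\Big(\tfrac57-\tfrac{25}{36}\Big)\int f^4\le\Big(4-\tfrac{25}6\Big)\int f^2 .
\]
The left side is positive and the right side is negative, a contradiction.
\end{proof}

The direct method provides a minimiser of $B$, which is stationary of index zero. We now construct further critical points.

\begin{proposition}\label{propminmax}
There are stationary sections $\sigma_j$, $j\ge1$, of finite index with $B(\sigma_j)\to\infty$.
\end{proposition}

\begin{proof}
The functional $B_\varepsilon$ is even and $C^2$ on $H^1$. It satisfies the Palais--Smale condition and has Fredholm Hessian. Let $c_j(\varepsilon)$ be the infimum of $\max B_\varepsilon\circ\Gamma$ over the odd continuous maps $\Gamma:S^{j-1}\to H^1$. If $c_j(\varepsilon)<B_\varepsilon(0)$, there is a critical point at this level with index less than $j$ \cite[Chapter 10]{Gh}.

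We first bound $c_j(\varepsilon)$ from above, using a device from \cite{GG}. Triangulate $M$. The Stiefel manifold of three-frames in $\R^{k+1}$ is $4$-connected, so $\E$ has orthonormal sections $s_1,s_2,s_3$ over the $5$-skeleton. Their radial extensions to the remaining simplices are of class $H^1$. Choose a piecewise linear map $F:M\to\R^3$ of rank three on each $7$-simplex. For $y\in S^{j-1}$, let $Z_y$ be the set of complex roots of $p_y(t)=\sum_{i=0}^{j-1}y_it^i$, and put
\[
q_y(t)=\operatorname{sgn}p_y(t)\,\min\{1,\operatorname{dist}(t,Z_y)\},\qquad U_y=\sum_{\alpha=1}^3q_y(F_\alpha)s_\alpha .
\]
The function $q_y$ is $1$-Lipschitz, and it is odd and continuous in $y$. Moreover, $\|U_y\|$ is at least the smaller of $1$ and the distance from $F$ to a set of at most $j^3$ points of $\R^3$. Hence $\int\|U_y\|^{-2}$ is bounded uniformly in $y$. It follows that $u_y=U_y/\max\{\|U_y\|,\varepsilon\}$ satisfies $B_\varepsilon(u_y)\le C_j$, with $C_j$ independent of $\varepsilon$. Applying the heat semigroup of $\nabla^*\nabla$ for a short time makes this family continuous in $H^1$. Thus $c_j(\varepsilon)\le C_j+1$, which is less than $B_\varepsilon(0)$ for small $\varepsilon$.

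By the Borsuk--Ulam theorem, every $\Gamma$ contains a section orthogonal to the first $j-1$ eigensections of $\nabla^*\nabla$. Therefore $\liminf_{\varepsilon\to0}c_j(\varepsilon)\ge\frac12\mu_j\operatorname{Vol}(M)$, where $\mu_j$ is the $j$-th eigenvalue.

Apply (F2) to the resulting critical points $u_i$, with $\varepsilon_i\to0$, and call the limit $\sigma_j$. Because of the index bound, every point, with at most $j-1$ exceptions, has a neighbourhood on which a subsequence is stable. There $\nu=0$, by \eqref{stab} and the zero capacity of $\Sigma$. Since $\nu$ has no atoms, it vanishes. So the convergence is strong, $\sigma_j$ is stationary, and $B(\sigma_j)\ge\frac12\mu_j\operatorname{Vol}(M)$.

Finally, let $\zeta$ be a smooth section. The sections $w_i=\|u_i\|^2\zeta-\langle\zeta,u_i\rangle u_i$ are orthogonal to $u_i$ and converge to $\zeta^\perp$ in $H^1$. We have $\lambda_i\ge0$ and $\lambda_i\|u_i\|^2=\|\nabla u_i\|^2-\frac12\Delta\|u_i\|^2$, so $\lambda_i\to\|\nabla\sigma_j\|^2$ as measures on $M\setminus\Sigma$. Consequently the upper limit of the Hessians at $w_i$ is at most $Q(\zeta^\perp)$. Thus $\sigma_j$ has index less than $j$.
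\end{proof}

\section{Harmonic sections for generic connections}

We now let the data vary in a parameter space $\mathcal P$, with the $C^\infty$-topology. There are two cases.
\begin{enumerate}[(a)]
\item $\mathcal P$ is the space of metric connections on $\E$, and $g$ is fixed.
\item $M$ is spin, $\mathcal P$ is the space of Riemannian metrics, and $\E$ is the real spinor bundle with its Levi-Civita connection. The spinor bundles of different metrics are identified isometrically with that of a reference metric, as in \cite{BG}.
\end{enumerate}
In both cases $\mathcal P$ is a Baire space. We write $B_P$ for the total bending associated with $P\in\mathcal P$.

\begin{definition}
Let $\sigma$ be a unit section which is harmonic for $P$ outside a non-empty finite set $S$ of conical singularities. We call $\sigma$ \emph{unobstructed} if $\zeta=0$ is the only smooth solution of $L\zeta=0$ on $M\setminus S$ such that
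\begin{equation}\label{mixed}
\frac{\partial^2}{\partial t\,\partial s}\Big|_{t=s=0}B_{P+th}\Big(\frac{\sigma+s\zeta}{\|\sigma+s\zeta\|}\Big)=0
\end{equation}
for every variation $h$ of $P$ compactly supported in $M\setminus S$. The integral is taken over the support of $h$.
\end{definition}

\begin{theorem}\label{thmeagre}
The parameters $P\in\mathcal P$ which admit an unobstructed section with conical singularities form a meagre set.
\end{theorem}

\begin{proof}
\emph{Fixing the singular points.} We can choose countably many families of the following kind. Each consists of a set $S=\{o_1,\dots,o_m\}$ and of diffeomorphisms $\Phi_a$ of $M$, with isometric lifts to $\E$, depending smoothly on $a$ in an open subset of $\R^{7m}$. They are chosen so that every non-empty finite subset of $M$ is $\Phi_a(S)$ for some family and some $a$. It suffices to treat one family. After pulling back by $\Phi_a$, we have a metric and a connection depending smoothly on $(P,a)$, and sections $u$ which are singular on the fixed set $S$.

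Let $\rho$ be a smooth positive function on $M\setminus S$ which equals the distance to $S$ near $S$. Using a fixed background connection, put
\[
|u|_*=\sup\big(\|u\|+\rho\|\nabla u\|+\rho^2\|\nabla^2u\|\big).
\]
The sections whose rescalings converge at each $o_i$ form a separable space for this norm. So the unobstructed solutions $(P,a,u)$ form a separable metric space, and every open cover of it has a countable subcover. It is therefore enough to fix one such solution $(P_0,a_0,u_0)$ and to prove the following claim.

\emph{For some $\epsilon>0$, the set $Z$ of those $P$ which admit a smooth solution $(P,a,u)$ on $M\setminus S$ with}
\begin{equation}\label{near}
\|P-P_0\|_{C^4}\le\epsilon,\qquad|a-a_0|\le\epsilon,\qquad|u-u_0|_*\le\epsilon
\end{equation}
\emph{is nowhere dense.}

The set $Z$ is closed, by local elliptic estimates. We must show that its interior is empty.

\emph{The linearisation.} Let $v_i$ be the link of $u_0$ at $o_i$. Call $\gamma$ a \emph{root} if $\gamma(\gamma+5)$ is an eigenvalue of the Jacobi operator of some $v_i$. Choose $\delta\in(0,1)$ so that no root has real part in $[-\delta,0)$. Let $X$ and $Y$ be the Hilbert spaces of sections of $u_0^\perp$ with norms
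\[
\|w\|_X^2=\int\rho^{2\delta-7}\big(\|w\|^2+\rho^2\|\nabla w\|^2+\rho^4\|\nabla^2w\|^2\big),\qquad
\|f\|_Y^2=\int\rho^{2\delta-3}\|f\|^2 .
\]
Thus $X$ allows growth up to the rate $\rho^{-\delta}$. It contains every $w$ with $|w|_*<\infty$.

In the variable $-\log\rho$, the coefficients of $\rho^2L$ converge at each end to those of the model \eqref{model}, multiplied by $r^2$. By the theorem of Lockhart and McOwen \cite{LM}, such an operator is Fredholm at each rate which is not the real part of a root, and its index changes by the number of roots crossed. Since $L$ is formally self-adjoint, its indices at the rates $-\delta$ and $-5+\delta$ are opposite. Between these rates there are two roots, counted with multiplicity, for each negative eigenvalue of a link, and there are no others. By Lemma \ref{lemindex},
\[
\ind(L:X\to Y)=-\sum_{i=1}^m\ind(v_i)\le-8m .
\]

Write the sections near $u_0$ as $u=w+\sqrt{1-\|w\|^2}\,u_0$ with $w\perp u_0$. Let $\mathcal N(P,a,w)$ be the component of $\nabla^*\nabla u-\|\nabla u\|^2u$ in $u_0^\perp$. For a finite-dimensional space $H$ of variations of $P_0$, the linearisation of $\mathcal N$ at $(P_0,a_0,0)$ is a Fredholm operator
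\[
\Lambda:H\oplus\R^{7m}\oplus X\to Y,\qquad \ind\Lambda\le\dim H-m .
\]
The elements of the cokernel of $L$ are smooth solutions of $L\zeta=0$ on $M\setminus S$. The pairing of $\zeta$ with $\Lambda h$ is the mixed derivative in \eqref{mixed}. As $u_0$ is unobstructed, we can choose $H$ so that $\Lambda$ is onto. Then $\dim\ker\Lambda\le\dim H-m$. If $\pi$ is a bounded projection onto $\ker\Lambda$, we have
\begin{equation}\label{fred}
\|z\|\le C\big(\|\Lambda z\|_Y+\|\pi z\|\big).
\end{equation}

\emph{The nonlinear estimate.} At each point, $\rho^2\mathcal N$ is a smooth function of $w$, $\rho\nabla w$, $\rho^2\nabla^2w$ and of the two-jets of the metric and the connection. Its derivatives are bounded uniformly on $M\setminus S$. Hence, on the range \eqref{near}, the derivative of $\mathcal N$ differs from $\Lambda$ by $O(\epsilon)$ as an operator $H\oplus\R^{7m}\oplus X\to Y$.

Let $P_1\in Z$, and let $z$ and $z'$ be two solutions satisfying \eqref{near} whose parameters lie in $P_1+H$. Then $z-z'\in H\oplus\R^{7m}\oplus X$ and $\|\Lambda(z-z')\|_Y\le C\epsilon\|z-z'\|$. For small $\epsilon$, independent of $P_1$, \eqref{fred} gives
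\[
\|z-z'\|\le2C\|\pi(z-z')\| .
\]
So $Z\cap(P_1+H)$ is a Lipschitz image of a subset of $\ker\Lambda$. Since $m\ge1$, it has measure zero in $P_1+H$. Thus $P_1$ is not an interior point of $Z$.
\end{proof}

\begin{lemma}\label{lemopen}
The set of $P\in\mathcal P$ for which every minimiser of $B_P$ is smooth is open.
\end{lemma}

\begin{proof}
Let $P$ lie in this set, let $P_i\to P$, and let $\sigma_i$ minimise $B_{P_i}$. Then $(\sigma_i)$ is a minimising sequence for $B_P$, so a subsequence converges strongly in $H^1$ to a minimiser, which is smooth. For some small fixed $r$ and all large $i$ in the subsequence, $r^{-5}\int_{B_r}\|\nabla\sigma_i\|^2$ is then small on every ball of radius $r$. By (F1), these $\sigma_i$ are smooth.
\end{proof}

In case (a) every section with conical singularities is unobstructed. Indeed, \eqref{mixed} says that
\[
\sigma\wedge\nabla_X\zeta+\zeta\wedge\nabla_X\sigma=0\qquad\text{for all }X .
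\]
Separating components gives $(\nabla\zeta)^\perp=0$ and $\zeta\wedge\nabla\sigma=0$. If $\zeta\ne0$, it has constant length, and so $\nabla\sigma$ has rank at most one. The links then have rank at most one, and the Bochner formula on $S^6$ shows that they are constant. This is a contradiction.

Combining this with Theorem \ref{thmeagre}, Propositions \ref{propcone} and \ref{propminmax}, and Lemma \ref{lemopen}, we obtain the following result.

\begin{theorem}\label{thconn}
Let $\E$ be a Riemannian vector bundle of rank at least eight over a closed Riemannian seven-manifold.
\begin{enumerate}[\rm(i)]
\item For an open and dense set of metric connections, every minimiser of the total bending is smooth.
\item For a residual set of metric connections, every stationary section of finite index is smooth, and the sphere bundle has smooth harmonic sections of arbitrarily large total bending.
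\end{enumerate}
\end{theorem}

\section{Unit spinors as harmonic sections}

We turn to case (b). The real spinor bundle has rank eight, and Clifford multiplication by vectors is skew-symmetric. A unit spinor $\psi$ defines a $G_2$-structure
\[
\phi(X,Y,Z)=\langle X\cdot Y\cdot Z\cdot\psi,\psi\rangle ,
\]
for orthonormal $X,Y,Z$. Every $G_2$-structure inducing the given metric and orientation arises in this way, from one of the finitely many spin structures, and $\psi$ is determined up to sign.

Write $\nabla_X\psi=T(X)\cdot\psi$. Then $T$ is the intrinsic torsion, and $\|\nabla\phi\|^2$ is a constant multiple of $\|T\|^2=\|\nabla\psi\|^2$. Equation \eqref{harm} is equivalent to $\operatorname{div}T=0$, the equation of a \emph{harmonic $G_2$-structure}. For these facts, see \cite{ACFH,G1}. We denote the Dirac operator by $D$.

\begin{lemma}\label{lemconf}
If $\zeta$ satisfies \eqref{mixed}, then on $M\setminus S$
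\begin{equation}\label{C}
\mathcal C:=6\langle\nabla\psi,\nabla\zeta\rangle-\langle D\psi,D\zeta\rangle=0 .
\end{equation}
\end{lemma}

\begin{proof}
Take $h=2fg$. The variation of $\nabla_X\psi$ is $-\frac12X\cdot\operatorname{grad}f\cdot\psi-\frac12X(f)\psi$. So the variation of $B$ is
\[
\int\Big(\tfrac52f\|\nabla\psi\|^2+\tfrac12\langle D\psi,\operatorname{grad}f\cdot\psi\rangle\Big)dv .
\]
Let $s$ be the scalar curvature. For any unit spinor, the Lichnerowicz formula shows that the one-form $X\mapsto\langle D\psi,X\cdot\psi\rangle$ has divergence $\|D\psi\|^2-\|\nabla\psi\|^2-s/4$. The variation therefore equals
\[
\int f\Big(3\|\nabla\psi\|^2-\tfrac12\|D\psi\|^2+\tfrac s8\Big)dv .
\]
Differentiating in the direction $\zeta$ gives \eqref{C}.
\end{proof}

A Jacobi field $\zeta\perp\psi$ satisfies
\begin{equation}\label{jac}
\nabla^*\nabla\zeta=\|\nabla\psi\|^2\zeta+2\langle\nabla\psi,\nabla\zeta\rangle\psi .
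\end{equation}
We show that adding \eqref{C} to \eqref{harm} and \eqref{jac} imposes a condition on the metric itself.

\begin{lemma}\label{lemjets}
There is a residual set of metrics with the following property. If a unit spinor $\psi$ and a spinor $\zeta\perp\psi$ are smooth solutions of \eqref{harm}, \eqref{jac} and \eqref{C} on an open subset of $M$, then $\zeta=0$.
\end{lemma}

\begin{proof}
We work in a chart of a countable atlas, with the orthonormal frame obtained from the coordinate frame by the Gram--Schmidt process. Then $g$ has $28$ components, and $\psi$ and $\zeta$ take values in $\R^8$.

\emph{Counting jets.} Choose linear coordinates $x_1,\dots,x_7$ and a constant symmetric matrix $h\ne0$. Write $g=g'+yh$, where $y$ is a function and $g'$ takes values in a fixed complement of $\R h$. Let $\mathcal K=0$ be a scalar equation of first order in $(g,\psi,\zeta)$. Then \eqref{harm}, \eqref{jac} and $\partial_1\mathcal K=0$ are $17$ equations of second order. They are affine in the $17$ quantities $\partial_1^2U$, where $U=(y,\psi,\zeta)$.

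Call a solution \emph{non-degenerate} at a point $q$ if the corresponding $17\times17$ matrix is invertible there. In that case we can solve for $\partial_1^2U$. By repeated differentiation, the $K$-jet of $U$ at $q$ is a smooth function of the $K$-jet of $g'$ and of those derivatives of $U$ of order at most $K$ which contain $\partial_1$ at most once. So the $K$-jet of $g$ at $q$ lies in the image of a smooth map defined on an open subset of a space of dimension at most
\[
27\binom{K+7}7+34\binom{K+6}6 .
\]
For large $K$ this is less than $28\binom{K+7}7$, the dimension of the space of $K$-jets of metrics. The image is then a countable union of compact null sets. Since taking the $K$-jet at $q$ is a continuous open map, the metrics admitting a solution which is non-degenerate at $q$ form a meagre set.

We use two kinds of equation $\mathcal K$. The first is $\mathcal C$. To define the second, put
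\[
\eta(X,Y,Z)=\langle X\cdot Y\cdot\psi,\nabla_Z\zeta\rangle+\langle X\cdot Y\cdot\zeta,\nabla_Z\psi\rangle ,
\]
and let $\mathcal C_{XYZ}=\eta(X,Y,Z)+\eta(X,Z,Y)$, where $X,Y,Z$ are orthonormal and have constant coefficients in our frame.

Non-degeneracy is an open condition on $q$, the coordinates, $h$ and $(X,Y,Z)$. We may therefore restrict these data to countable dense sets, and discard the countable union of the corresponding meagre sets. It remains to show that a solution with $\zeta\ne0$ is non-degenerate for some choice of the data.

\emph{The symbol.} Let $\xi=(dx_1)^\sharp$ be a unit vector at $q$, and suppose that $h\xi=0$. By the formula for the variation of the spin connection \cite{BG}, changing $\partial_1g$ by $h$ and $\partial_1\psi$ arbitrarily changes $\nabla_V\psi$ at $q$ by
\[
\tfrac14\,\xi\cdot hV\cdot\psi+\langle\xi,V\rangle\beta .
\]
Here the spinor $\beta$ is the change of $\partial_1\psi$, plus a term which comes from the rotation of the frame. The same formula holds for $\zeta$, with a spinor $\beta'$.

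Since $h\xi=0$, the rows of the matrix which come from \eqref{harm} and \eqref{jac} are just $-\beta$ and $-\beta'$. So the matrix is invertible if and only if $\delta\mathcal K\ne0$ for the variation
\begin{equation}\label{symbol}
\delta\nabla_V\psi=\tfrac14\,\xi\cdot hV\cdot\psi,\qquad\delta\nabla_V\zeta=\tfrac14\,\xi\cdot hV\cdot\zeta .
\end{equation}

Shrink the open set so that $\zeta$ vanishes nowhere. Suppose first that $\mathcal C_{XYZ}\ne0$ at some point, for some orthonormal triple. Take $\mathcal K=\mathcal C$, $\xi=X$ and $h=Y^\flat\otimes Z^\flat+Z^\flat\otimes Y^\flat$. Then \eqref{symbol} gives
\[
\delta D\psi=\tfrac14(Y\cdot X\cdot Z+Z\cdot X\cdot Y)\cdot\psi=0,
\]
and similarly $\delta D\zeta=0$. Hence $\delta\mathcal C=\frac32\mathcal C_{XYZ}\ne0$.

Otherwise, all the equations $\mathcal C_{XYZ}=0$ hold throughout the open set. Clifford multiplication identifies $\Lambda^4\R^7$ with the space of trace-free symmetric endomorphisms of $\R^8$. Since $\psi$ and $\zeta$ are non-zero and orthogonal, at any given point there are orthonormal vectors $X,Y,\xi,Z$ with $\langle\psi,X\cdot Y\cdot\xi\cdot Z\cdot\zeta\rangle\ne0$. Take $\mathcal K=\mathcal C_{XYZ}$ and $h=Z^\flat\otimes Z^\flat$. Then \eqref{symbol} gives
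\begin{align*}
\delta\mathcal K&=\tfrac14\langle X\cdot Y\cdot\psi,\xi\cdot Z\cdot\zeta\rangle+\tfrac14\langle X\cdot Y\cdot\zeta,\xi\cdot Z\cdot\psi\rangle\\
&=-\tfrac12\langle\psi,X\cdot Y\cdot\xi\cdot Z\cdot\zeta\rangle\ne0 .
\end{align*}
In both cases the solution is non-degenerate.
\end{proof}

By Lemmas \ref{lemconf} and \ref{lemjets}, for a residual set of metrics every harmonic unit spinor with conical singularities is unobstructed. By Theorem \ref{thmeagre}, a residual set of metrics therefore admits no such spinor. We now apply Propositions \ref{propcone} and \ref{propminmax} and Lemma \ref{lemopen} to each of the finitely many spin structures. This proves our main result.

\begin{theorem}\label{thG2}
Let $M$ be a closed connected spin seven-manifold.
\begin{enumerate}[\rm(i)]
\item There is an open and dense set of metrics $g$ for which every unit spinor minimising the total bending is smooth. In particular, among all $G_2$-structures $\phi$ inducing such a metric, the energy $\int_M\|\nabla\phi\|^2dv$ attains its minimum at a smooth harmonic one.
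\item There is a residual set of metrics $g$ for which every stationary unit spinor of finite index is smooth. Each such metric is induced by infinitely many smooth harmonic $G_2$-structures, and their energies are unbounded.
\end{enumerate}
\end{theorem}

\section{Examples of singular harmonic sections}

\begin{example}[A locally conformal parallel structure]
A constant unit spinor on $\R^7$ is harmonic for every metric $e^{2f}g_{\rm flat}$. This follows from the formula for the change of connection in the proof of Lemma \ref{lemconf}. By stereographic projection it defines a harmonic unit spinor on $S^7$ minus a point, for every metric conformal to the round one. The missing point is a conical singularity, whose link is an equator of $S^7$. Thus conformal variations alone do not remove singularities, although they are the only ones used in Lemma \ref{lemconf}.
\end{example}

\begin{example}[A connection whose minimisers are singular]\label{exsing}
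Let $M=\R^7/(4R\,\mathbb Z)^7$, where $R$ is a large integer, and let $r=|x|$. On the ball $B_2$, take $\E=\R^8$ and $\sigma=(x/r,0)$. Let $\chi(r)\in[0,1]$ equal $1$ near $0$ and vanish for $r\ge1$. Define on $B_1$
\[
\nabla=d-(1-\chi)\,\sigma\wedge d\sigma,\qquad\text{where }(\sigma\wedge w)u=\langle\sigma,u\rangle w-\langle w,u\rangle\sigma .
\]
Then $\nabla\sigma=\chi\,d\sigma$, and $\sigma$ is weakly harmonic with $\|\nabla\sigma\|^2=6\chi^2/r^2$.

For $r\ge1$ the bundle $\sigma^\perp=TS^6\oplus\R$ is trivial. So we can extend $\E=\R\sigma\oplus\sigma^\perp$ over $M$, with $\sigma$ parallel outside $B_1$. Outside $B_2$, give $\sigma^\perp$ a fixed $\mathbb Z^7$-periodic connection which has no non-zero parallel section on the unit cube. Then $\int\|\zeta\|^2\le C\int\|\nabla\zeta\|^2$ on $M\setminus B_1$ for all $\zeta\perp\sigma$, with $C$ independent of $R$.

Put $q(w)=\int(\|\nabla w\|^2-\|\nabla\sigma\|^2\|w\|^2)$. For any unit section $u$ and any constant $c$,
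\[
2B(u)-2B(\sigma)=q(u)=q(u-c\sigma).
\]
Write $w=u-c\sigma=f\sigma+\zeta$, and choose $c$ so that $f$ has mean zero on $B_R\setminus B_{R/2}$. The inequalities of Poincar\'e and Hardy give $\int_{B_R\setminus B_1}\|w\|^2/r^2\le C\int\|\nabla w\|^2$. Now multiply $w$ by the cut-off function which equals $1$ on $B_1$ and $1-\log r/\log R$ on $B_R\setminus B_1$. The sharp Hardy inequality in $\R^7$ gives
\[
\frac{25}4\int_{B_1}\frac{\|w\|^2}{r^2}\le\Big(1+\frac C{\log R}\Big)^2\int_M\|\nabla w\|^2 .
\]
Since $6<25/4$, for large $R$ we have $q(w)>0$ unless $w=0$. Hence the only minimisers of $B$ are the singular sections $\pm\sigma$. So the genericity assumption cannot be removed from Theorem \ref{thconn}(i).
\end{example}

\end{document}
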